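# The cuspidal cohomology of $\mathrm{GL}_n(\mathbb Z)$ is nonzero for every $n\ge 76$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{GL}_n/\mathbb Q$ has a cuspidal automorphic representation of level one and weight zero for every $n\ge76$. This confirms an expectation of Boxer, Calegari and Gee. We also count the self-dual ones asymptotically as $n\to\infty$, uniformly in the weight.

## 1. Introduction

A cuspidal automorphic representation $\pi$ of $\mathrm{GL}_n/\mathbb Q$ has *level one* if it is unramified at every prime. Its *weights* are the $n$ entries of its infinitesimal character. It has *weight zero* if these are $\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2$. A level one, weight zero $\pi$ exists if and only if $H^*_{\rm cusp}(\mathrm{GL}_n(\mathbb Z),\mathbb C)\neq0$.

**Previous results.** There is no such $\pi$ for $1<n\le 23$ (Fermigier [Fe]), or for $1<n<27$ (Miller [Mi]). Boxer, Calegari and Gee [BCG] found the first examples, for $n=79,105,106$. Their method gives further sporadic $n$, but is not known to give infinitely many. They expect such $\pi$ for all large $n$, and write that they "do not know how to prove this, even conditionally on Langlands functoriality" [BCG, Remark 1.1]. They also ask for the least such $n>1$, which they place between 27 and 79. In small rank, self-dual forms of level one have been counted by computer [CR, Ta, CT].

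**New results.** Put
$$z_j=\tfrac12|\zeta(1-2j)|,\qquad m_g=z_1z_2\cdots z_g .$$

**Theorem A.** *Let $n\ge76$ and $g=\lfloor n/2\rfloor$. The number of self-dual cuspidal representations of $\mathrm{GL}_n/\mathbb Q$ of level one and weight zero is $2m_g(1+\theta)$, where $|\theta|<10^{-3}$ and $\theta=O(g^{-g/2})$. Consequently*
$$\dim H^i_{\rm cusp}(\mathrm{GL}_n(\mathbb Z),\mathbb C)\ \ge\ m_g=n^{(1/4+o(1))n^2}$$
*for every $i$ with $\lfloor n^2/4\rfloor\le i\le\lfloor n^2/4\rfloor+\lfloor (n-1)/2\rfloor$.*

The second assertion follows from the first by [Cl, Lemme 3.14] and [BCG, Remark 1.2]. The existence question now remains open only for $27\le n\le75$.

A *weight set* is a finite set $W$ of positive numbers contained in $\mathbb Z$ or in $\frac12+\mathbb Z$. Let $g=|W|$. We count self-dual cuspidal representations of level one in three families.

| number | $W$ | weights of $\pi$ | split group $G$ |
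|---|---|---|---|
| $\nu_{\mathsf B}(W)$ | half-integral | $\pm W$ | $\mathrm{SO}_{2g+1}$ |
| $\nu_{\mathsf C}(W)$ | integral | $\pm W\cup\{0\}$ | $\mathrm{Sp}_{2g}$ |
| $\nu_{\mathsf D}(W)$ | integral | $\pm W$ | $\mathrm{SO}_{2g}$, $g$ even |

For odd $g$ we have $\nu_{\mathsf D}(W)=0$, because the central character must be trivial. Let $\mathcal M_W$ be the irreducible algebraic representation of $G$ with infinitesimal character $W$.

**Theorem B.** *Let $g\ge38$ and let $G$ be of type $\mathsf B$ or $\mathsf C$. In type $\mathsf C$ assume $\sum_{w\in W}w\equiv g(g+1)/2 \pmod 2$. Then*
$$\nu_G(W)=2m_g\,\dim\mathcal M_W\,(1+\theta),$$
*where $|\theta|<10^{-3}$ and $\theta=O(g^{-g/2})$ uniformly in $W$.*

The parity condition says that $-1$ acts trivially on $\mathcal M_W$. It is known to be necessary [CR]. Theorem A is the case $\mathcal M_W=\mathbb C$.

**Method.** We use the idea of Bajpai, Harder, Horozov and Moya Giusti [BHHM]: compute an Euler characteristic from torsion elements, counted by resultants, and compare it with the contributions of Levi subgroups. Extracting $\nu_G$ from an Euler characteristic by induction follows [CR, Ta].

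The new ingredients are two estimates uniform in the rank. Sections 3 and 4 bound the total contribution of noncentral torsion. They do so by dominating the masses for $G$ by the resultant count for $\mathrm{GL}_N$. Sections 5 and 6 bound all endoscopic, nontempered and Eisenstein contributions.

We use Arthur's classification [Ar]. The inputs on which it was originally conditional are supplied by the preprints [AGIKMS] and [HD].

Throughout, $\log=\log_2$.

## 2. Known results

View $G$ as acting on a lattice $L_G$ of rank $N\in\{2g,2g+1\}$. In type $\mathsf C$ it is unimodular and alternating. In type $\mathsf D$ it is a sum of $g$ hyperbolic planes, and in type $\mathsf B$ we add $\langle2\rangle$. Put $\varepsilon=-1$ in type $\mathsf C$ and $\varepsilon=1$ otherwise. Put $\eta=|\det L_G|\in\{1,2\}$.

Let $\Gamma=G(\mathbb Z)\cap G(\mathbb R)^0$, and let $K\subset G(\mathbb R)^0$ be maximal compact. Put $\iota=(-1)^{\dim(G(\mathbb R)/K)/2}$. Let $c_G$ be the index of the Weyl group of $K$ in that of $G$. Thus $c_G=2^g$ in type $\mathsf C$, and $c_G=2\binom g{\lfloor g/2\rfloor}$ otherwise.

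**(W) Wall's formula** ([Br]; [BHHM, §5]). Summing over the torsion conjugacy classes of $\Gamma$,
$$\chi(\Gamma,\mathcal M):=\sum_i(-1)^i\dim H^i(\Gamma,\mathcal M)=\sum_{(\gamma)}\chi_{\rm orb}(C_\Gamma(\gamma))\operatorname{tr}(\gamma^{-1}|\mathcal M).$$
By Harder's formula [Ha], the sum of $\chi_{\rm orb}(C_\Gamma(\gamma))$ over central $\gamma$ is $2\iota c_Gm_g$ in types $\mathsf B,\mathsf C$. It is $4\iota c_Gz_{g/2}m_{g-1}$ in type $\mathsf D$.

For $g\ge3$ put $t_G=c_G^{-1}\sum_{(\gamma)}|\chi_{\rm orb}(C_\Gamma(\gamma))|$. For $g\le2$ put $t_G=100$. Then
$$|\chi(\Gamma,\mathcal M)|\le c_Gt_G\dim\mathcal M. \tag{1}$$
Indeed, for $g\le 2$ the group $\Gamma$ is a central quotient of $\mathrm{SL}_2(\mathbb Z)$, $\mathrm{SL}_2(\mathbb Z)^2$ or $\mathrm{Sp}_4(\mathbb Z)$, and (1) follows from the torsion tables in [BHHM, §5.1] and [BHM, §5]. We set $t_{\mathsf D}=0$ for odd $g$.

**(A) Arthur's classification in level one.** Let $\mathcal A(G)$ be the space of square-integrable automorphic forms of level one. For $\pi$ self-dual cuspidal of level one and $j\ge1$, the symbol $\pi[j]$ has the weights $w+\frac{j-1}2,w+\frac{j-3}2,\dots,w+\frac{1-j}2$, where $w$ runs over the weights of $\pi$. A *parameter* for $(G,W)$ is a formal sum $\psi=\boxplus\,\pi_i[j_i]$ whose weights are $\pm W$, together with $0$ in type $\mathsf C$. Then
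$$H^*(\mathfrak g,K;\mathcal A(G)\otimes\mathcal M_W)=\bigoplus_\psi H_\psi,\qquad \dim H_\psi\le c_G .$$
If $\psi=\pi[1]$, then $H_\psi$ has dimension exactly $c_G$ and lies in the middle degree.

This is [Ar, Theorem 1.5.2], as made explicit in [Ta, §4]. The real packets are Adams–Johnson packets [AMR], and each has total cohomology of dimension $c_G$ by [VZ]. For $\psi=\pi[1]$, every discrete series in the packet occurs once. In type $\mathsf D$, Arthur's multiplicity $2$ is shared equally between $\mathcal M_W$ and its outer twist.

**(F) Franke's spectral sequence** [Fr, Theorems 14, 18, 19]. There is a spectral sequence converging to $H^*(\Gamma,\mathcal M_W)$ whose first page is, up to degree shifts, a direct sum of spaces
$$H^*(\mathfrak m,K\cap M(\mathbb R);\mathcal A(M)\otimes\mathcal M_{W,w}). \tag{2}$$
Here $M$ is the Levi factor of a standard parabolic, and $\mathfrak m$ is its derived Lie algebra. The module $\mathcal M_{W,w}$ is attached to a Kostant representative $w$. Each pair (parabolic, $w$) occurs at most once, and $M=G$ occurs unshifted.

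In general Franke takes a colimit over a groupoid of Weyl elements. Our infinitesimal character is regular, so the groupoid has no nontrivial automorphisms and the colimit is a direct sum.

**Volumes.** A nondegenerate rational quadratic form on a Lie algebra gives Haar measures at all places, through $|\det(\text{Gram})|^{1/2}$. Their product is the Tamagawa measure. On isometry groups we use the form $\frac12\operatorname{tr}(xy)$.

Put $y_j=(j-1)!/(2\pi)^j$, so that $z_j=\zeta(2j)y_{2j}$. The group $U(a)\subset\mathrm{GL}_{2a}(\mathbb R)$ has inverse volume $u_a=y_1\cdots y_a$. Let $v(a)$ be $2^{\varepsilon a/2}$ times the inverse volume of the compact symplectic or special orthogonal group in dimension $a$:
$$v(a)=y_2y_4\cdots y_a\quad(\varepsilon=-1),\qquad v(a)=2^{a/2}\prod_{j=2}^a\frac{\Gamma(j/2)}{2\pi^{j/2}}\quad(\varepsilon=1).$$
For $\varepsilon=1$ the duplication formula gives $v(2g)=2^gy_g\,y_2y_4\cdots y_{2g-2}$.

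Define
$$\ell(x)=\frac{x^2}4\log\frac{x}{2\pi e^{3/2}},\qquad \ell^+=\max(\ell,0),\qquad \Lambda=\ell(2g+\tfrac12).$$
Both $\ell^+$ and $\ell'(x)=\frac x2\log\frac x{2\pi e}$ are convex, and $\ell^+=0$ on $[0,28]$.

**Lemma 1.** *We have $u_a\le2^{2\ell(a)}$, $\ v(a)\le2^{1+\ell(a-\varepsilon/2)}$, and $g^{-1/2}2^\Lambda\le m_g\le2.4\cdot2^\Lambda$.*

*Proof.* Stirling's formula gives
$$e^{-1/(24x)}\le\frac{\Gamma(x+\frac12)}{\sqrt{2\pi}\,(x/e)^x}\le1 .$$
Hence $y_j\le2^{2\ell'(j-1/2)}$ and $\sqrt2\,\Gamma(j/2)/(2\pi^{j/2})\le2^{\ell'(j-1)}$. A convex function is at most its mean on any interval centred at the given point. Applying this to $\ell'$ gives the upper bounds, since $2^{-\ell(1/2)}<1.29$ and $\prod_j\zeta(2j)<1.83$.

For the lower bound put $x=2j-\frac12$. The two estimates lose at most $\frac1{24x}+\frac1{6(x-1)}\le\frac{13}{36j}$ in $\ln y_{2j}$. So $m_g\ge\zeta(2)(eg)^{-13/36}2^\Lambda\ge g^{-1/2}2^\Lambda$. ∎

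## 3. Torsion with a given characteristic polynomial

Let $g\ge3$. Let $P=\prod\Phi_m^{a_m}$ be the characteristic polynomial of a torsion element of $\Gamma$, and let $\mu(P)$ be its contribution to $t_G$.

Let $S$ consist of $2$ and the primes dividing some $m$ with $a_m>0$. Put $r=|S|$ and $\sigma=\prod_{p\in S}\frac p{p-1}$. Then
$$\sigma\le r+1,\qquad r(r-1)\le\sum_{p\in S,\ p>2}(p-1)\le N-a_1-a_2. \tag{3}$$
Write $H_j=\sum_{i\le j}1/i$, $\ Z_a=\prod_{j=2}^a\zeta(j)$ and $Z=Z_\infty<2.3$. Put $\tilde v(a)=v(a)$ for $a\ne2$, and $\tilde v(2)=(2g+1)/12$. Define
$$h_m(a)=\begin{cases}2^{r+2}\sigma\,\tilde v(a)&m=1,2,\\ 2(\sigma H_gZ_a^2u_a)^{\varphi(m)/2}&m\ge3,\end{cases}\qquad h(P)=\prod_{a_m>0}h_m(a_m).$$
For a polynomial with roots $x_i$, listed with multiplicity, put
$$\Delta=\prod_{i<j,\ x_i\ne x_j}|x_i-x_j|.$$

**Proposition 2.**

(i) *We always have $\mu(P)\le2\eta^{N/2}\Delta(P)h(P)$.*

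(ii) *Suppose $P=(x\mp1)^{N-k}P_1$ with $P_1(\pm1)\neq0$ and $1\le k<N/2$. Then*
$$\mu(P)\le2Z\xi\,|P_1(\pm1)|^{N/2+1}\Delta(P_1)h(P),$$
*where $\xi=2^{(k+1)/2},\ 1,\ 2^{(k-N)/2}$ in types $\mathsf B,\mathsf C,\mathsf D$ respectively.*

*Proof.* Fix $V=\mathbb Q^N$ with a semisimple operator $\gamma$ of characteristic polynomial $P$. Its commutant is $E=\prod M_{a_m}(\mathbb Q(\zeta_m))$. Let $\mathcal F$ be the space of $\gamma$-invariant $\varepsilon$-symmetric forms on $V$.

All lattices below are $\gamma$-stable. Call a pair $(L,\beta)$, with $\beta\in\mathcal F$, *admissible* if it is isometric to $L_G$. We use the same word over $\mathbb Z_p$.

**Step 1: reduction to local masses.** Conjugacy classes with polynomial $P$ in $\operatorname{Aut}(L_G)$ correspond to admissible pairs modulo $E^\times$. We retain those that lie in $\Gamma$. Passing from these classes to $\Gamma$-classes multiplies $\sum|\chi_{\rm orb}|$ by $[\operatorname{Aut}(L_G):\Gamma]$. This index is $1$ in type $\mathsf C$ and $4$ otherwise.

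Fix $\beta$, and let $\tilde I=\operatorname{Aut}(V,\beta,\gamma)$. This group has a unitary factor for each $m\ge3$, and a symplectic or orthogonal factor for $m=1,2$. Let $o$ be the number of orthogonal factors, and let $I$ be the identity component.

A torsion element of $\Gamma$ lies in a compact maximal torus of $G(\mathbb R)$, so $I(\mathbb R)$ contains one. By Gauss–Bonnet [Ha], an arithmetic subgroup of $I$ has $|\chi_{\rm orb}|$ equal to its covolume times $c(I)/\operatorname{vol}(I_c)$. Here $I_c$ is the compact form, and $c(I)$ is the Euler characteristic of $I_c$ modulo a maximal compact subgroup of $I(\mathbb R)$.

The sum of $c(I)$ over the possible real classes of $\beta$ is at most $c_G$ in type $\mathsf C$, and at most $c_G/2$ otherwise. To see this, note that a factor $U(i,j-i)$ contributes $\binom ji$. So does a special orthogonal factor of rank $j$ with $i$ positive planes. A factor $\mathrm{Sp}_{2j}$ contributes $2^j$. In type $\mathsf C$ the signatures are unconstrained, which gives $2^g$. In the orthogonal case the total number of positive planes is fixed, and Vandermonde's identity gives $\binom g{\lfloor g/2\rfloor}$.

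The rational class of $\beta$ is determined by its classes at $S\cup\{\infty\}$. Indeed, for $p\notin S$ each isotypic summand of $V_p$ contains a self-dual lattice. The discriminants of the orthogonal summands are therefore $S$-units modulo squares, so they are determined at $S\cup\{\infty\}$. They determine the classes at all $p\notin S$, and the Hasse principle applies. Moreover, for $p\notin S$ the admissible lattices form one $I(\mathbb Q_p)$-orbit.

Put $\mathfrak M_p=\sum1/\operatorname{vol}\operatorname{Aut}(L,\beta,\gamma)$, summed over admissible pairs over $\mathbb Z_p$ modulo $E_p^\times$. Passing between $\tilde I$ and $I$ gives a factor $2^{-o}$ globally and a factor $2^o$ at each $p\in S$. With $\tau$ the Tamagawa number, we obtain
$$\mu(P)\le2\max_\beta\left(\frac{2^{o(r-1)}\tau(I)}{\operatorname{vol}(I_c)\prod_{p\notin S}\operatorname{vol}I(\mathbb Z_p)}\right)\prod_{p\in S}\mathfrak M_p. \tag{4}$$
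Euler products at $s=1$ are taken in order of increasing $p$.

**Step 2: forgetting the form.** Give $E_p^\times$ the measure defined by $\operatorname{tr}(xy)$. On the nondegenerate elements of $\mathcal F_p$ use the invariant metric
$$\langle X,Y\rangle_\beta=\tfrac12\operatorname{tr}(\beta^{-1}X\beta^{-1}Y).$$
Let $\rho(L)$ be the volume of the set of admissible forms on $L$.

Split $E_p=E^+\perp E^-$ into self-adjoint and skew-adjoint elements for $\beta$. The differential at $1$ of $x\mapsto\beta(x\cdot,x\cdot)$ has kernel $E^-=\operatorname{Lie}I$. On $E^+$ it pulls the metric back to $2\operatorname{tr}(xy)$. Also $\dim E^+-\dim E^-=\varepsilon(a_1+a_2)$. Integrating over the orbits of $\operatorname{Aut}(L,\gamma)$ gives
$$\mathfrak M_p=|2|_p^{-\varepsilon(a_1+a_2)/2}\sum_{L\bmod E_p^\times}\frac{\rho(L)}{\operatorname{vol}\operatorname{Aut}(L,\gamma)} .$$

Order the isotypic summands of $V_p$ to get a flag. Since $\mathbb Z[\zeta_m]$ is a maximal order, $E_p^\times$ acts transitively on the possible graded lattices $\operatorname{gr}L$. Fix one of them, $L^\circ$. Its stabilizer is $\prod_m\mathrm{GL}_{a_m}(\mathbb Z[\zeta_m]\otimes\mathbb Z_p)$. Inserting the volume of this group,
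$$\mathfrak M_p=|2|_p^{-\varepsilon(a_1+a_2)/2}\prod_m\Big(|\operatorname{disc}\Phi_m|_p^{-a_m^2/2}\prod_{j=1}^{a_m}\zeta_{\mathbb Q(\zeta_m),p}(j)\Big)\sum_{\operatorname{gr}L=L^\circ}\rho(L). \tag{5}$$

**Step 3: bounding $\rho(L)$.** Call a form on $L$ *even* if its matrix is $X'+\varepsilon\,{}^tX'$ with $X'$ integral. Admissible forms lie in the lattice $\mathcal F(L)$ of invariant even forms. So it suffices to bound the volume of $\mathcal F(L)$ for the constant metric $\langle\,,\rangle_\beta$, for each admissible $\beta$.

Let $C$ be integral and $\varepsilon$-symmetric, and let $X,Y$ be even. Transposition shows that $\frac12\operatorname{tr}(CXCY)=\operatorname{tr}(CX'CY)$, which is integral. Thus if $\beta$ is unimodular, the metric is integral on $\mathcal F(L)$, and every sublattice has volume at most $1$ in its span.

In type $\mathsf B$ at $p=2$, write $\beta^{-1}=C+\frac12f\,{}^tf$ with $C$ integral and $f$ a basis vector. The metric acquires the extra term
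$$\tfrac12\Big({}^t(Xf)\,C\,(Yf)+\tfrac{X(f,f)}2\cdot\tfrac{Y(f,f)}2\Big).$$
This is half an integral form that factors through $X\mapsto Xf$. A sublattice on which that map has rank at most $j$ has Gram determinant in $2^{-j}\mathbb Z_2$, and hence volume at most $2^{j/2}$. In all cases, then,
$$\rho(L)\le|\eta|_p^{-N/2}. \tag{6}$$

For (ii) we need more. The local masses are unchanged by $\gamma\mapsto-\gamma$, so assume that $V_0=V_p^\gamma$ has dimension $n_0=N-k$. Write $V_p=V_0\oplus V_1$, and correspondingly $\mathcal F_p=\mathcal F_0\perp\mathcal F_1$. Put $L_0=L\cap V_0$ and $\delta=[\operatorname{pr}_0L:L_0]$.

The volume of $\mathcal F(L)$ is the volume of $\mathcal F(L)\cap\mathcal F_1$ times that of the projection of $\mathcal F(L)$ to $\mathcal F_0$. The first factor is at most $|\eta|_p^{-k/2}$, by the argument just given.

For the second factor, choose a basis $e_i$ of $L_0$ such that the vectors $p^{-c_i}e_i$ form a basis of $\operatorname{pr}_0L$, with $c_1\ge c_2\ge\cdots$. We have $c_i=0$ for $i>k$, because $\operatorname{pr}_0L/L_0$ is a quotient of $L/L_0$.

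Every $X\in\mathcal F(L)$ is integral on $L_0\times\operatorname{pr}_0L$. So $p^{c_i}$ divides $X(e_i,e_j)$ for $i<j$. The projection therefore has index at least
$$p^{\sum_i c_i(n_0-i)}\ge\delta^{\,n_0-(k+1)/2}$$
in the lattice of all even forms on $L_0$. The inequality is Chebyshev's sum inequality. That lattice has volume
$$|2|_p^{(1+\varepsilon)n_0/4}\,|\det\beta|_{L_0}|_p^{-(n_0+\varepsilon)/2}.$$
The dual of $L_0$ is the projection of the dual of $L$, so $|\det\beta|_{L_0}|_p^{-1}\le\delta\,|\eta|_p^{-1}$. Altogether,
$$\rho(L)\le\xi_p\,\delta^{\,1-(n_0-k)/2},\qquad\text{where }\xi_2=\xi\text{ and }\xi_p=1\text{ for }p>2. \tag{7}$$

**Step 4: counting lattices.** Let $V'$ and $V''$ have coprime characteristic polynomials $P'$ and $P''$. Consider the lattices in $V'\oplus V''$ with given intersection $L'\subset V'$ and given projection $L''\subset V''$. They correspond to the $\gamma$-fixed elements of $\operatorname{Hom}(L'',V'/L')$, so there are $|\operatorname{Res}(P',P'')|_p^{-1}$ of them. This is the local form of the resultant count in [Ho] and [BHHM].

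By induction, the sum in (5) has $\prod_{m<m'}|\operatorname{Res}(\Phi_m^{a_m},\Phi_{m'}^{a_{m'}})|_p^{-1}$ terms. The product over $p\in S$ of these numbers and of the discriminant factors in (5) is exactly $\Delta(P)$. With (6), these factors contribute at most $\eta^{N/2}\Delta(P)$ to (4).

For (ii), put $V_0$ first in the flag and fix $L''=\operatorname{pr}_1L$. The group $T=L''/(1-\gamma)L''$ has order $|P_1(1)|_p^{-1}$ and at most $k$ generators. The lattice $L$ corresponds to a homomorphism $T\to V_0/L_0$, whose image has order $\delta$. At most $[T:T']^{n_0}$ homomorphisms have a given kernel $T'$. Hence
$$\sum_L\delta^{\,1-(n_0-k)/2}\le|T|^{N/2+1}\sum_{T'\subset T}|T'|^{-N/2-1}\le|T|^{N/2+1}\prod_{i=0}^{k-1}\zeta_p(\tfrac N2+1-i).$$
The last step uses duality in $T$ and the zeta function that counts sublattices of $\mathbb Z_p^k$. Since $k<N/2$, the product of these zeta factors over all $p$ is at most $Z$. By (7), we may therefore replace $\eta^{N/2}\Delta(P)$ by $Z\xi|P_1(1)|^{N/2+1}\Delta(P_1)$.

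**Step 5: the remaining factors.** What is left of (4) and (5), apart from the leading $2$, is a product over $m$. We show that its $m$-th factor is at most $h_m(a)$, where $a=a_m$.

The Tamagawa number is $2$ for unitary groups and nontrivial special orthogonal groups, and $1$ for symplectic groups [We]. Partial summation gives $|L(1,\chi)|\le H_{\varphi(f)/2}$ for a nontrivial Dirichlet character modulo $f$.

*Unitary factors.* Let $j=\varphi(m)/2\le g$, and let $\chi$ be the quadratic character of $\mathbb Q(\zeta_m)/\mathbb Q(\zeta_m)^+$. The Tamagawa number and the real volume give $2u_a^j$. The Euler factors at $s=1$ give
$$L(1,\chi)\prod_{p\in S}\zeta_{\mathbb Q(\zeta_m)^+,p}(1)\le(H_g\sigma)^j,$$
because $L(s,\chi)$ is a product of $j$ odd Dirichlet $L$-functions. The Euler factors at $s=2,\dots,a$ give at most $Z_a^{2j}$.

*Symplectic and orthogonal factors.* The real volume and the power of $|2|_2$ in (5) give $v(a)$. The Tamagawa number and the factor $2^{r-1}$ give at most $2^r$. The factors $\zeta_p(1)$ for $p\in S$ give $\sigma$. The other Euler factors give at most $\zeta(2)Z<4$, except for $\mathrm{SO}_2$.

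For $\mathrm{SO}_2$ they give at most $\zeta(2)L(1,\chi)$, with $\chi$ a character modulo $4\prod_{p\in S}p$. It is nontrivial because the plane is definite. By (3) this quantity is at most $\zeta(2)(1+\ln2+(N-2)/e)\le N$. Here $v(2)=1/\pi$, so $Nv(2)\le4\tilde v(2)$. ∎

## 4. Summing over characteristic polynomials

Put $Q=2^q$, where
$$q=\log6\quad(3\le g\le9),\qquad q=\tfrac92\quad(10\le g\le37),\qquad q=\tfrac g4\log\tfrac g{26}\quad(g\ge38).$$
We claim that
$$\ell^+(g+\tfrac12)\le gq-\max\big(g^2/70,\ 5+\log g\big). \tag{8}$$
For $g\le27$ the left side is $0$ and (8) is immediate. For $g\ge28$ the maximum is $g^2/70$. For $28\le g\le37$, use $\ell^+(g+\frac12)/g\le\ell(37.5)/37<3.93$. For $g\ge38$, use $gq-\ell(g)>0.0287g^2$ and $\frac12\ell'(g+\frac12)<0.01g^2$.

**Lemma 3.** *Let $J=12.4$ for $g\le9$, and $J=3g$ for $g\ge10$. Then $\sigma H_g\le J$ for every $P$, and*
$$J\sum_{a=1}^gZ_a^2u_aQ^{-2a}\le\tfrac1{16},\qquad\sum_{a=1}^g\tilde v(a)Q^{-a}\le\tfrac25 .$$
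*In type $\mathsf C$ the second sum runs over even $a$.*

*Proof.* For $g\le9$, (3) gives $r\le4$, so $\sigma\le35/8$. For $g\ge10$ it gives $\sigma\le2+\sqrt{2g+1}$. The first assertion follows.

For $a\le27$ we have $Z_a^2u_a\le1/(2\pi)$ and $v(a)\le2$, by Lemma 1 and $u_1=1/(2\pi)$. These $a$ therefore contribute at most
$$\frac J{2\pi(Q^2-1)}<0.057\qquad\text{and}\qquad\frac2Q+\frac{2g+1}{12Q^2}+\frac2{Q^2(Q-1)}<0.39 .$$
For $28\le a\le g$, convexity and (8) give $\ell^+(a+\frac12)\le aq-ag/70\le aq-0.4g$. These $a$ contribute at most $3gZ^2(g-27)2^{-0.8g}<0.001$ and $2(g-27)2^{-0.4g}<0.002$. ∎

Define
$$\Psi_0=12+(2g+1)(1+q)+\tfrac{17}{64}(2g+1)^2,\qquad\Psi_1=20+g+q+\ell^+(2g-\tfrac12),$$
$$\Theta_g=2^{\Psi_0+1}+(g+1)2^{\Psi_1}.$$

**Proposition 4.** *For $g\ge3$, each of $t_{\mathsf B}-2m_g$, $\ t_{\mathsf C}-2m_g$ and $4^gt_{\mathsf D}$ is at most $\Theta_g$. For $g\ge38$ we have $\Theta_g/m_g\le2^{-10}$, and $\Theta_g/m_g=O(g^{-g/2})$.*

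*Proof.* For $j$ points on the unit circle, $\sum_{i<i'}|x_i-x_{i'}|^2\le j^2$. Since $\ln t\le t/e$, this gives $\Delta\le e^{j^2/(2e)}\le2^{17j^2/64}$. In case (ii) of Proposition 2 it follows that
$$|P_1(\pm1)|^{N/2+1}\Delta(P_1)=|P_1(\pm1)|^{N/2+1-k}\,\Delta\big((x\mp1)^kP_1\big)\le2^{k(N/2+1)+k^2/16}.$$

If $r(r-1)\le k$, then $2^{r+2}(r+1)\le\kappa:=2^{6+k/4}$. By (3), we may replace $2^{r+2}\sigma$ by $\kappa$ in $h_m$, taking $k=N$ in case (i). We also replace $\sigma H_g$ by $J$. Lemma 3 then gives
$$1+\sum_{a\le g}h_m(a)Q^{-a\varphi(m)}\le\begin{cases}\kappa/2&m=1,2,\\1+2\cdot4^{-\varphi(m)}&m\ge3.\end{cases}$$
The product over $m\ge3$ is less than $2$, because three values of $m$ have $\varphi(m)=2$ and the others satisfy $m\le\varphi(m)^2$.

Consider cyclotomic products of degree $k$ with all multiplicities at most $g$. By the last display, the sum of $\prod h_m(a_m)$ over them is at most $\kappa^2Q^k/2$. It is at most $\kappa Q^k$ if one of the roots $\pm1$ is excluded.

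Suppose first that neither $1$ nor $-1$ has multiplicity greater than $N/2$. Then all multiplicities are at most $g$. By Proposition 2(i), these $P$ contribute at most $2^{F_0}$, where
$$F_0=12+N(1+q)+\tfrac{17}{64}N^2 .$$
By Proposition 2(ii) and Lemma 1, the remaining nonscalar $P$ with a given $k$ contribute at most
$$4Z\xi\kappa^2\,v(N-k)\,Q^k\,2^{k(N/2+1)+k^2/16}\le2^{F(k)},$$
where
$$F(k)=17+k(\tfrac N2+2+q)+\tfrac{k^2}{16}+\ell^+(N-\tfrac\varepsilon2-k).$$
In type $\mathsf D$, the values of $\eta$ and $\xi$ improve both bounds by a factor $2^{-g}$.

The function $F$ is convex, and (8) gives $F(N/2)\le F_0-\log g$. So the noncentral part of $t_G$ is at most
$$2^{F_0+1}+g\,2^{F(1)},$$
times $2^{-g}$ in type $\mathsf D$. In types $\mathsf B$ and $\mathsf C$ we have $N-\varepsilon/2=2g+\frac12$. Hence $F_0\le\Psi_0$ and $F(1)\le\Psi_1$, as required.

In type $\mathsf D$ the central part is $4z_{g/2}m_{g-1}\le2^{3-g}v(2g)$. Therefore
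$$4^gt_{\mathsf D}\le2^{g+F_0+1}+g\,2^{g+F(1)}+2^{g+4+\ell(2g-1/2)} .$$
The first term is at most $2^{\Psi_0}$, and the third is at most $2^{\Psi_1}$. For $g\ge18$ the second is at most $g2^{\Psi_1}$, since $\ell'(2g-1)\ge g$. For $4\le g\le16$ it is at most $2^{\Psi_0}$, since $\ell^+(2g-\frac32)<27$. This proves the first assertion.

Now let $g\ge38$. By Lemma 1,
$$\Theta_g/m_g\le\sqrt g\,\big(2^{\Psi_0+1-\Lambda}+(g+1)2^{\Psi_1-\Lambda}\big).$$
At $g=38$ we have $\Psi_0<2064.4$ and $2109.5<\Lambda<2109.6$. For $g\ge38$, differentiation in $g$ gives $\Psi_0'\le g\log g-1.7g$ and $\Lambda'\ge2g\log g-6.19g$. So $(\Psi_0-\Lambda)'<-0.7g$.

Convexity of $\ell'$ gives
$$\Psi_1-\Lambda\le20+g+q-g\log\tfrac g{\pi e}.$$
The right side is less than $-18.6$ at $g=38$, and has derivative less than $-2$ for $g\ge38$. It equals $-\frac34g\log g+O(g)$. Since $39\sqrt{38}<2^8$, both remaining assertions follow. ∎

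## 5. Contributions of smaller groups

For a weight set $W$ of size $g$, let $\lceil W\rceil=\{l_1<\dots<l_g\}$ be obtained by rounding up. Put
$$d(W)=\prod_i\frac{l_i}i\prod_{i<j}\frac{l_j^2-l_i^2}{j^2-i^2}.$$
This is the dimension of the representation of $\mathrm{Sp}_{2g}$ with infinitesimal character $\lceil W\rceil$. Weyl's dimension formula gives
$$d(W)\le\dim\mathcal M_W\le2^gd(W)\ \text{ in type }\mathsf B,\qquad\dim\mathcal M_W\le4^{g-1}d(W)\ \text{ in type }\mathsf D. \tag{9}$$
Indeed, in type $\mathsf B$ the ratio lies between $1$ and $\prod_{i\le j}\frac{i+j}{i+j-1}=2^g$. In type $\mathsf D$ it equals $\frac{(2g-1)!}{(g-1)!\prod l_i}\le\binom{2g-1}g$.

**Lemma 5.** *For $0<a<g$,*
$$\sum_{U\subset W,\ |U|=a}d(U)\,d(W\setminus U)\le4^{a(g-a)}d(W).$$

*Proof.* For a fixed set of positions $U$, the ratio $d(U)d(W\setminus U)/d(W)$ is a constant times $\prod_{i\in U,\,j\notin U}|l_i^2-l_j^2|^{-1}$. It is therefore largest when $l_i=i$ for all $i$.

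In that case equality holds. Skew Howe duality [Hw] decomposes $\bigwedge(\mathbb C^{2a}\otimes\mathbb C^{g-a})$ under $\mathrm{Sp}_{2a}\times\mathrm{Sp}_{2(g-a)}$. There is one irreducible summand for each $U\subset\{1,\dots,g\}$ of size $a$, with infinitesimal character given by $U$ and its complement. Now compare dimensions. ∎

For a nonempty weight set $U$, let $b(U)$ be the sum of two terms:

- the number of symbols $\pi[j]$ with weights $\pm U$ or, if $U$ is integral, $\pm U\cup\{0\}$;
- an *Eisenstein term*, equal to $2$ if $|U|=1$, to $8\max U$ if $|U|=2$, and to $0$ otherwise.

Put $s(W)=\sum\prod_ib(U_i)$, summed over all ordered partitions of $W$ into nonempty sets $U_i$. Let $\nu(W)=\nu_{\mathsf B}(W)$ for half-integral $W$, and $\nu(W)=\nu_{\mathsf C}(W)+\nu_{\mathsf D}(W)$ for integral $W$. Put $\operatorname{err}(W)=s(W)-\nu(W)\ge0$.

**Lemma 6.** *In types $\mathsf B$ and $\mathsf D$,*
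$$\big|\iota c_G^{-1}\chi(\Gamma,\mathcal M_W)-\nu_G(W)\big|\le\operatorname{err}(W).$$
*In type $\mathsf C$ the same holds with $\operatorname{err}(W)+\nu_{\mathsf D}(W)$ on the right.*

*Proof.* Apply (F). A Levi subgroup has the form $M=\prod\mathrm{GL}_{n_i}\times G'$. A pair (parabolic, $w$) is determined by a sequence of disjoint subsets $U_i\subset W$ of sizes $n_i$, with a sign attached to each element. The remaining set $W'$ gives the infinitesimal character for $G'$. We regard split $\mathrm{SO}_2$ as $\mathrm{GL}_1$.

Suppose that some $n_i\ge3$, or that $G'=\mathrm{SO}_{2g'}$ with $g'$ odd. Then every element of $K\cap M(\mathbb R)$ fixes a nonzero vector in the noncompact part $\mathfrak p$ of $\mathfrak m$. In the first case, an element of $O(n_i)$ acts reducibly on $\mathbb R^{n_i}$, so it fixes a nonzero traceless symmetric matrix. In the second, the two components of an element of $S(O(g')\times O(g'))$ share an eigenvalue $\pm1$. Thus the virtual representation $\sum(-1)^i\bigwedge^i\mathfrak p$ vanishes, and (2) has Euler characteristic zero.

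In the other cases we bound the Euler characteristic of (2) by its total dimension. This can only increase if we replace $K\cap M(\mathbb R)$ by its identity component. The Künneth formula then applies.

- A factor $\mathrm{GL}_1$ contributes $1$ for each of its two signs.
- A factor $\mathrm{GL}_2$ with a $j$-dimensional coefficient module contributes at most $2j$, by Eichler–Shimura. For $U_i=\{u>u'\}$ the four sign choices give $j=u\pm u'$, each twice. The total is at most $8u$.
- By (A), $G'$ contributes at most $c_{G'}\le c_G$ for each parameter for $(G',W')$.

A parameter partitions $W'$ into sets labelled by symbols $\pi[j]$. In type $\mathsf C$ we first delete the summand $1[1]$ if it is present, which loses no information. List these sets after the $U_i$, in any fixed order. After division by $c_G$, the contributions are then bounded by distinct terms in the expansion of $s(W)$.

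The terms counted by $\nu(W)$ arise only for $M=G$, from $\psi=\pi[1]$ or, in type $\mathsf C$, from $\psi=\pi[1]\boxplus1[1]$. By (A), parameters of the first kind contribute exactly $\iota c_G\nu_G(W)$. There are $\nu_{\mathsf D}(W)$ of the second kind. ∎

Define recursively, with each $t_G$ taken in rank $g$,
$$R_g=\sum_{a=1}^{g-1}4^{a(g-a)}A_aA_{g-a},\qquad A_g=100+2^gt_{\mathsf B}+t_{\mathsf C}+4^gt_{\mathsf D}+8R_g .$$

**Lemma 7.** *If $|W|=g$, then $\operatorname{err}(W)\le(17+2R_g)\,d(W)$ and $s(W)\le A_g\,d(W)$.*

*Proof.* We use induction on $g$. By Lemma 5, partitions with at least two parts contribute at most
$$\sum_{\emptyset\ne U\subsetneq W}s(U)s(W\setminus U)\le R_g\,d(W).$$
The Eisenstein term of $b(W)$ is at most $16d(W)$. At most one symbol $1[j]$ occurs in $b(W)$.

It remains to count the symbols $\pi[j]$ in $b(W)$ with $j\ge2$ and $\pi$ on $\mathrm{GL}_{n'}$, $n'\ge2$. Put $k=\lfloor n'/2\rfloor\le g/2$. Since $n'j\in\{2g,2g+1\}$, the integer $n'$ determines $j$. It therefore determines the set $U$ of positive weights of $\pi$.

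Either $\lceil U\rceil$ or $\lceil U\rceil+1$ is a subset of $\lceil W\rceil$. Adding $1$ to all weights increases $d$, so Lemma 5 gives $d(U)\le4^{k(g-k)}d(W)$. There are thus at most $A_k4^{k(g-k)}d(W)$ such $\pi$. Each $k$ comes from two values of $n'$, and $A_{g-k}\ge2$. So these symbols number at most $R_gd(W)$ in all. This proves the bound on $\operatorname{err}(W)$.

Finally, Lemma 6, (1) and (9) give
$$s(W)=\nu(W)+\operatorname{err}(W)\le(2^gt_{\mathsf B}+t_{\mathsf C}+4^gt_{\mathsf D})\,d(W)+4\operatorname{err}(W)\le A_g\,d(W).\qquad∎$$

## 6. Solving the recursion

For a sequence $x_g$, write $\bar x_g=2^{-g^2-17g}x_g$. Then $\bar R_g=\sum_{a=1}^{g-1}\bar A_a\bar A_{g-a}$.

**Lemma 8.** *We have $\sum_{g\le37}\bar A_g\le\frac1{16}$.*

*Proof.* Put $\omega_g=\bar A_g-8\bar R_g$. The partial sums $\Sigma_j=\sum_{g\le j}\bar A_g$ satisfy $\Sigma_j\le\sum_{g\le j}\omega_g+8\Sigma_{j-1}^2$. By induction it suffices to prove $\sum_{g\le37}\omega_g\le\frac1{32}$.

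Directly, $\omega_1+\omega_2<0.0016$. For $3\le g\le37$, Proposition 4 gives $A_g-8R_g\le100+(2^g+2)(2m_g+\Theta_g)$. By Lemma 1,
$$\omega_g\le2.5\cdot2^{E_0}+48\cdot2^{E_1}+6\cdot2^{E_2},$$
where $E_0,E_1,E_2$ are obtained by subtracting $g^2+16g$ from $\Psi_0$, $\Psi_1$ and $\ell^+(2g+\frac12)$ respectively.

The function $E_0$ is a convex quadratic on each of $[3,9]$ and $[10,37]$. It has the following upper bounds.

| $g$ | 3 | 4 | 9 | 10 | 37 |
|---|---|---|---|---|---|
| $E_0<$ | $-6.88$ | $-14$ | $-48$ | $-15$ | $-42$ |

Hence $E_0<-14$ for $4\le g\le37$.

In $E_1$ we may replace $q$ by $9/2$. Then $E_1$ and $E_2$ are decreasing while their $\ell^+$ term vanishes, and convex afterwards. We have
$$\ell(72.5)<1793,\qquad\ell(73.5)<1870,\qquad\ell(74.5)<1947.7 .$$
Checking endpoints gives $E_1<-29$ on $[3,37]$ and $E_2\le-57$ on $[3,36]$. Also $E_2(37)<-13.3$. Therefore
$$\sum_{g\le37}\omega_g<0.0016+2.5\,(2^{-6.88}+34\cdot2^{-14})+6\cdot2^{-13.3}+10^{-5}<0.029<\tfrac1{32}.\qquad∎$$

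**Lemma 9.** *For $g\ge38$ we have $R_g\le2^{-23}m_g$ and $A_g\le2^{g+2}m_g$. Moreover $R_g/m_g=O(g^{-g})$.*

*Proof.* Lemma 1 gives $2^{16}<\bar m_{38}<2^{21}$. We have $\bar m_g/\bar m_{g-1}=2^{-2g-16}z_g$. Also $z_{39}>77!/(2\pi)^{78}>2^{169}$, and $z_{g+1}>100z_g$ for $g\ge39$. So for $g\ge39$ the ratios $\bar m_g/\bar m_{g-1}$ increase and exceed $2^{75}$.

We use induction on $g$, and consider the terms $\bar A_a\bar A_b$ of $\bar R_g$. By Lemma 8, those with $a,b\le37$ sum to at most $2^{-8}$. For $g=38$ there are no others.

Every other term is at most $2^g\bar m_{g-1}$. If $a\le37<b$, it is at most $2^{b-2}\bar m_b$. If $a,b\ge38$, it is at most
$$2^{g+4}\bar m_a\bar m_b\le2^{g+4}\bar m_{38}\bar m_{g-38}\le2^g\bar m_{g-1}.$$
Hence
$$\frac{R_g}{m_g}\le\frac{2^{-8}}{\bar m_g}+\frac{g\,2^{3g+16}}{z_g},$$
with the last term omitted for $g=38$. The right side is at most $2^{-24}+2^{-30}$, and it is $O(g^{-g})$. Finally, Proposition 4 gives
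$$A_g\le100+(2^g+2)(2+2^{-10})m_g+8R_g\le2^{g+2}m_g.\qquad∎$$

**Proof of Theorem B.** By hypothesis the centre of $\Gamma$ acts trivially on $\mathcal M_W$. So (W) and Proposition 4 give
$$\big|\iota c_G^{-1}\chi(\Gamma,\mathcal M_W)-2m_g\dim\mathcal M_W\big|\le\Theta_g\dim\mathcal M_W .$$
For integral $W$, Lemma 6, (1), (9) and Proposition 4 give
$$\nu_{\mathsf D}(W)\le\tfrac14\Theta_g\,d(W)+\operatorname{err}(W).$$
Now apply Lemmas 6 and 7 to $G$, using $d(W)\le\dim\mathcal M_W$. We obtain
$$\big|\nu_G(W)-2m_g\dim\mathcal M_W\big|\le\big(\tfrac54\Theta_g+34+4R_g\big)\dim\mathcal M_W .$$
By Proposition 4 and Lemma 9, the quotient $(\frac54\Theta_g+34+4R_g)/(2m_g)$ is less than $10^{-3}$ for $g\ge38$, and it is $O(g^{-g/2})$. This proves Theorem B, and with it Theorem A. ∎

## References

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.

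[AMR] N. Arancibia, C. Mœglin, D. Renard, *Paquets d'Arthur des groupes classiques et unitaires*, Ann. Fac. Sci. Toulouse 27 (2018).

[Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61, 2013.

[BCG] G. Boxer, F. Calegari, T. Gee, *Cuspidal cohomology classes for* $\mathrm{GL}_n(\mathbb Z)$, J. Amer. Math. Soc. 38 (2025), 509–520.

[BHHM] J. Bajpai, G. Harder, I. Horozov, M. Moya Giusti, *Boundary and Eisenstein cohomology of* $\mathrm{SL}_3(\mathbb Z)$, Math. Ann. 377 (2020).

[BHM] J. Bajpai, I. Horozov, M. Moya Giusti, *Euler characteristic and cohomology of* $\mathrm{Sp}_4(\mathbb Z)$ *with nontrivial coefficients*, arXiv:1905.01547.

[Br] K. S. Brown, *Complete Euler characteristics and fixed-point theory*, J. Pure Appl. Algebra 24 (1982).

[Cl] L. Clozel, *Motifs et formes automorphes*, in Automorphic forms, Shimura varieties, and L-functions I, Academic Press, 1990.

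[CR] G. Chenevier, D. Renard, *Level one algebraic cusp forms of classical groups of small rank*, Mem. Amer. Math. Soc. 237 (2015).

[CT] G. Chenevier, O. Taïbi, *Discrete series multiplicities for classical groups over* $\mathbb Z$ *and level 1 algebraic cusp forms*, Publ. Math. IHÉS 131 (2020).

[Fe] S. Fermigier, *Annulation de la cohomologie cuspidale de sous-groupes de congruence de* $\mathrm{GL}_n(\mathbb Z)$, Math. Ann. 306 (1996).

[Fr] J. Franke, *Harmonic analysis in weighted* $L_2$*-spaces*, Ann. Sci. ÉNS 31 (1998).

[Ha] G. Harder, *A Gauss–Bonnet formula for discrete arithmetically defined groups*, Ann. Sci. ÉNS 4 (1971).

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

[Ho] I. Horozov, *Euler characteristics of arithmetic groups*, Math. Res. Lett. 12 (2005).

[Hw] R. Howe, *Perspectives on invariant theory*, The Schur Lectures, Israel Math. Conf. Proc. 8, 1995.

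[Mi] S. D. Miller, *The highest lowest zero and other applications of positivity*, Duke Math. J. 112 (2002).

[Ta] O. Taïbi, *Dimensions of spaces of level one automorphic forms for split classical groups using the trace formula*, Ann. Sci. ÉNS 50 (2017).

[VZ] D. Vogan, G. Zuckerman, *Unitary representations with nonzero cohomology*, Compositio Math. 53 (1984).

[We] A. Weil, *Adeles and algebraic groups*, Birkhäuser, 1982.
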